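\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
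\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Ground states of the Einstein--Dirac system]{Ground states of the Einstein--Dirac system: existence, filled shells and symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Einstein--Dirac equations, ground state, unfilled shells, symmetry breaking.}
\subjclass[2020]{35Q75, 35Q41, 83C20}

\begin{abstract}
We consider $N$ Dirac particles of mass $m$ bound by their own gravitational field. For every even $N$ up to a fixed fraction of $(M_{\rm Pl}/m)^3$, and without any spatial symmetry, we prove that the Einstein--Dirac equations have a ground state: a static solution of least ADM mass among the weak-field ones with $N$ orthonormal spinors of positive frequency. Every ground state occupies exactly the $N$ lowest positive levels of its Dirac operator, and the next level is strictly higher. For $N=4,6,12,14,16,\dots$ and light particles, no ground state is spherically symmetric. The proof carries Meng's second-order expansion of the Dirac--Fock energy over to general relativity.
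\end{abstract}

\maketitle

\section{Introduction}

A cold star of fermions is held together by gravity and supported by the exclusion principle. Its mean-field description in general relativity goes back to Ruffini and Bonazzola \cite{RB}: the $N$ particles fill the $N$ lowest positive levels of the Dirac operator of a static spacetime, and their energy-momentum tensor generates this spacetime. This paper asks whether such a solution of the Einstein--Dirac (ED) equations exists, and whether it has least mass. We answer both questions for every even $N\le c\,(M_{\rm Pl}/m)^3$, where $M_{\rm Pl}$ is the Planck mass and $c>0$ is an absolute constant. This is the order of the maximal particle number found by Oppenheimer and Volkoff \cite{OV}.

Finster, Smoller and Yau \cite{FSY} computed spherically symmetric solutions with $N=2$. Existence proofs for this case are due to Bird \cite{Bird}, Rota Nodari \cite{RN} and Stuart \cite{Stuart}; the last two perturb the Choquard equation. Larger $N$ has been studied numerically, again in spherical symmetry, with all particles in one angular momentum shell \cite{LHHD,AB} or in several shells \cite{IS}. A variational theory for general $N$ is available when gravity is Newtonian and the Dirac operator is replaced by $\sqrt{m^2-\Delta}$, see Lieb and Yau \cite{LY} and Lenzmann and Lewin \cite{LL}. For the ED equations we know of no published proof that a solution of least mass exists, nor of any published construction of a static, asymptotically flat solution without spherical symmetry.

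There are three obstacles. The Dirac operator is unbounded from below, and its positive subspace depends on the unknown metric. The gravitational action is indefinite. Finally, if one relaxes the problem to density matrices, the highest level may be only partly occupied, and then one does not obtain $N$ normalized spinors.

The first and third obstacles also occur in the Dirac--Fock model. There S\'er\'e \cite{Sere} absorbs the positivity constraint into the energy by a fixed-point iteration. Meng \cite{Meng} shows that the resulting energy differs from the energy with a frozen Dirac sea by an error which is quadratic in the defect of self-consistency, with a coefficient smaller than the interaction. This yields a second-order expansion, to which he applies the argument of Bach, Lieb, Loss and Solovej \cite{BLLS} against unfilled shells.

We follow Meng's scheme with two changes. Since the metric enters the principal symbol of the Dirac operator, we iterate on the metric instead of the state, and we smooth the positive projector. We also estimate in Schatten norms, so that the small parameter is $GN^{2/3}$ and not $GN$. The counterpart of Meng's error bound is Theorem \ref{th:error}. It has three consequences.
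\begin{itemize}
\item Distant clusters attract each other according to Newton's law. This gives compactness, hence ground states (Theorem \ref{th:exist}).
\item The Fermi shell of a ground state is full (Theorem \ref{th:shell}). This needs a new argument, because the interaction has no sign.
\item For certain $N$, a full Fermi shell is incompatible with spherical symmetry (Theorem \ref{th:break}). A spherical ansatz therefore misses the ground state in general.
\end{itemize}

Section \ref{sec:model} contains the definitions and the results. In Section \ref{sec:prop} we derive the second-order expansion and study minimizers. Existence is proved in Section \ref{sec:exist}, symmetry breaking in Section \ref{sec:break}, and the error bound in Section \ref{sec:error}. The appendices contain operator estimates and the regularity and decay of bound states.

\section{Model, ground state problem and main results}\label{sec:model}

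We use units in which $\hbar$, $m$ and the speed of light equal $1$. Newton's constant is then $G=(m/M_{\rm Pl})^2$. We set
\[
\eps:=GN^{2/3},\qquad L:=N^{1/3}.
\]
Unless stated otherwise, $c$, $C$ and the constants implied by $\lesssim$ and $O(\cdot)$ are absolute. We write $p=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Schatten classes are denoted by $\fS_r$, and $\|w\|_{-1}^2=\langle w,(-\Delta)^{-1}w\rangle$ is the squared norm of $\dot H^{-1}(\R^3)$.

\subsection{The static Einstein--Dirac equations}
We write a static metric on $\R\times\R^3$ as
\[
\mathbf g=-e^{2U}dt^2+e^{-2U}h,\qquad h=I+K,
\]
and call $g=(U,K):\R^3\to\R\times{\rm Sym}_3$ the field. Let
\[
\cX:=\{g\in L^6;\ \nabla g\in H^1\},\quad [g]:=\|g\|_\infty+\|\nabla g\|_3+\|\nabla^2g\|_2,\quad \cU:=\{g\in\cX;\ [g]<\delta_0\},
\]
where $\delta_0$ is a small absolute constant. We often use the Sobolev and Gagliardo--Nirenberg bounds
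\begin{equation}\label{eq:GN}
\begin{gathered}
\|g\|_\infty+\|\nabla g\|_3\lesssim\|\nabla g\|_2^{1/2}\|\nabla^2g\|_2^{1/2},\qquad \|\nabla g\|_4^2\lesssim\|g\|_\infty\|\nabla^2g\|_2,\\
\|aw\|_{-1}\lesssim(\|a\|_\infty+\|\nabla a\|_3)\|w\|_{-1}.
\end{gathered}
\end{equation}

Take the orthonormal frame $e_0=e^{-U}\partial_t$, $e_l=e^U\sum_j(h^{-1/2})_{lj}\partial_j$, and multiply spinors by $\det(e^{-2U}h)^{1/4}$. The conserved scalar product becomes that of $L^2(\R^3;\C^4)$, and the Dirac equation becomes $i\partial_t\psi=H_g\psi$, where \cite[(2.14)--(2.16)]{OST}
\begin{equation}\label{eq:H}
H_g=\D_g+e^U\beta,\quad \beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\D_g=\begin{pmatrix}0&d_g\\d_g&0\end{pmatrix},\quad d_g=\frac12\sum_j(a^jp_j+p_ja^j)+b .
\end{equation}
Here $a^j=e^{2U}\sum_l(h^{-1/2})_{jl}\sigma_l$ with the Pauli matrices $\sigma_l$, and $b$ is a real constant times $e^U\sum\epsilon^{lmn}\mathbf g([e_l,e_m],e_n)$. Thus $b$ is linear in $\nabla K$, with coefficients smooth in $g$. If $(U,h)$ is replaced by $(U+\phi_1,e^{\phi_2}h)$, then $\D_g$ becomes $e^{\phi}\D_ge^{\phi}$ with $\phi=\phi_1-\phi_2/4$.

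We write $\psi=(u,v)$ for the upper and lower components. Time reversal $\cT(u,v)=(i\sigma_2\bar u,i\sigma_2\bar v)$ commutes with $H_g$, and $\cT^2=-1$. Hence every eigenvalue of $H_g$ has even multiplicity. For a unit vector $\psi$, we denote the projector on its Kramers pair by
\[
\Pi_\psi:=|\psi\rangle\langle\psi|+|\cT\psi\rangle\langle\cT\psi|.
\]

The source $\Theta_\psi=(s_\psi,\tau_\psi)$ of $\psi\in H^1$ is defined by $\langle\psi,dH_g[k]\psi\rangle=\int\Theta_\psi\cdot k$. With $q_\psi:={\rm Re}\,\psi^*\D_g\psi$, the scaling rule above and an integration by parts give
\begin{gather}
s_\psi=2q_\psi+e^U\psi^*\beta\psi,\qquad \tr(\tau_\psi h)=-\tfrac12q_\psi,\label{eq:source}\\
|\Theta_\psi-(|\psi|^2,0)|\lesssim|\psi|\big(|\nabla\psi|+|v|+(|g|+|\nabla g|)|\psi|\big).\label{eq:source2}
\end{gather}
If $g\in\cU$ and $H_g\psi=\lambda\psi$ with $0<\lambda\le1$, then $\lambda$ is close to $1$ (Lemma \ref{lem:op}), and
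\begin{equation}\label{eq:s}
s_\psi=\lambda|\psi|^2+q_\psi=2\lambda|\psi|^2-e^U\psi^*\beta\psi\ge\tfrac12|\psi|^2 .
\end{equation}

Let $T[\psi]$ be the energy-momentum tensor of the solution $e^{-i\lambda t}\psi$, that is, the metric variation of the Dirac action. It is divergence free. For a static variation $k$,
\begin{equation}\label{eq:T}
\int\Theta_\psi\cdot k=-\frac12\int T^{\mu\nu}[\psi]\,\delta\mathbf g_{\mu\nu}\sqrt{-\det\mathbf g}\,dx .
\end{equation}
Since $\cT$ implements $t\mapsto-t$, we have $T_{0j}[\cT\psi]=-T_{0j}[\psi]$. We use harmonic coordinates for $h$:
\begin{equation}\label{eq:gauge}
Y^j:=-\sum_i\partial_i\mathfrak h^{ij}=0,\qquad\text{where }\mathfrak h:=\sqrt{\det h}\;h^{-1}.
\end{equation}

\begin{definition}[Solutions and ground states]\label{def:sol}
An \emph{$N$-fermion solution} consists of a smooth $g\in\cU$ satisfying \eqref{eq:gauge} and of orthonormal $\psi_1,\dots,\psi_N\in H^1$ such that
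\begin{equation}\label{eq:ED}
H_g\psi_j=\lambda_j\psi_j,\quad 0<\lambda_j<1,\qquad {\rm Ric}_{\mathbf g}-\tfrac12R_{\mathbf g}\,\mathbf g=8\pi G\sum_{j=1}^NT[\psi_j].
\end{equation}
It is a \emph{ground state} if its ADM mass is least among all $N$-fermion solutions.
\end{definition}

We will see that every such solution satisfies, as $|x|\to\infty$,
\begin{equation}\label{eq:asym}
g=\Big(-\frac{G\cM}{|x|},0\Big)+o(|x|^{-1}),\qquad \nabla g=\nabla\Big(-\frac{G\cM}{|x|},0\Big)+o(|x|^{-2}).
\end{equation}
So it is asymptotically flat, and its ADM mass is $\cM$.

\subsection{The Einstein--Dirac energy}
Per unit time and up to a boundary term, the Einstein--Hilbert action of $\mathbf g$ is $(16\pi G)^{-1}\int(R_h-2|\nabla U|_h^2)\sqrt{\det h}$. We change its sign, remove the second derivatives and add a gauge term. With the Christoffel symbols of $h$ and the summation convention, this gives $G^{-1}S(g)$, where
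\begin{equation}\label{eq:S}
S(g):=\frac1{16\pi}\int\mathfrak h^{ij}\big(2\partial_iU\partial_jU-\Gamma^l_{im}\Gamma^m_{jl}+\Gamma^l_{ij}\Gamma^m_{lm}\big)+\frac12|Y|^2=:\frac12\int Q_g(\nabla g,\nabla g).
\end{equation}
The symmetric bilinear form $Q_g$ depends smoothly on $g(x)$. After an integration by parts, the quadratic part of $S$ is
\[
\frac1{16\pi}\int2|\nabla U|^2+\frac14|\nabla K|^2-\frac18|\nabla\tr K|^2=\frac12\int\nabla g\cdot M\nabla g,\qquad Mg:=\Big(\frac U{4\pi},\frac{K-\frac12(\tr K)I}{32\pi}\Big).
\]
The matrix $M$ is invertible but indefinite. The self-interaction of a source $\Theta=(s,\tau)$ is
\begin{equation}\label{eq:W}
W(\Theta):=\langle\Theta,(-\Delta)^{-1}M^{-1}\Theta\rangle=4\pi\|s\|_{-1}^2+32\pi\big(\|\tau\|_{-1}^2-\|\tr\tau\|_{-1}^2\big).
\end{equation}

Fix $\chi\in C_c^\infty((0,\infty);[0,1])$ with $\chi=1$ on $[\frac12,2]$. For a self-adjoint trace-class operator $\gamma$, let
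\[
F(g):=\chi(H_g)(H_g-1)\chi(H_g),\qquad \cL(\gamma,g):=\Tr(\gamma F(g))+G^{-1}S(g).
\]
The first term of $\cL$ is the energy, rest mass removed, of the state $\chi(H_g)\gamma\chi(H_g)$. This state is orthogonal to the Dirac sea of $g$, and it replaces the projected state $P^+\gamma P^+$ of \cite{Sere,Meng}. We define $\Theta(\gamma,g)$ by $\Tr(\gamma\,dF(g)[k])=\int\Theta(\gamma,g)\cdot k$.

Let $P=\one_{[1/2,2]}(H_g)$. For $\psi=P\psi$, the function $t\mapsto\langle\psi,\chi(H_{g+tk})\psi\rangle$ is maximal at $t=0$. By polarization, $P\,d\chi(H_g)[k]\,P=0$. Therefore
\begin{equation}\label{eq:PdP}
\Theta(|\psi\rangle\langle\psi|,g)=\Theta_\psi\qquad\text{if }\psi=P\psi .
\end{equation}

Following Lieb \cite{Lieb}, we allow mixed states. For $0\le\nu\le N$, let
\[
\Gamma_\nu:=\{\gamma;\ 0\le\gamma\le1,\ \cT\gamma=\gamma\cT,\ \Tr\gamma\le\nu\},\qquad \widetilde\Gamma:=\{\gamma=\gamma^*;\ \|\gamma\|\le2,\ \|\gamma\|_{\fS_1}\le2N\}.
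\]

\begin{assumption}\label{ass}
The integer $N\ge2$ is even, and $0<\eps\le\eps_0$, where $\eps_0$ is a sufficiently small absolute constant.
\end{assumption}

This assumption is in force throughout. The next lemma is proved in Section \ref{sec:error}.

\begin{lemma}[The self-consistent field]\label{lem:field}
There is an absolute constant $R$ with the following property. The set
\[
\cB:=\{g\in\cX;\ \|\nabla g\|_2\le R\eps L^{1/2},\ \|\nabla^2g\|_2\le R\eps L^{-1/2}\}
\]
is contained in $\cU$, and $[g]\lesssim\eps$ on $\cB$. For each $\gamma\in\widetilde\Gamma$, the functional $\cL(\gamma,\cdot)$ has exactly one critical point $g(\gamma)$ in $\cU$, and $g(\gamma)\in\frac12\cB$.
\end{lemma}

\begin{definition}[ED energy]
For $\gamma\in\widetilde\Gamma$ and $0\le\nu\le N$, we set
\[
E(\gamma):=\cL(\gamma,g(\gamma)),\qquad I(\nu):=\inf_{\Gamma_\nu}E .
\]
\end{definition}

The energy is translation invariant, and $g(0)=0$, $E(0)=0$.

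\subsection{Main results}
We denote by $\lambda_1\le\lambda_2\le\cdots$ the eigenvalues of $H_g$ in $(0,1)$, repeated with multiplicity.

\begin{theorem}[The Fermi shell is full]\label{th:shell}
Under Assumption \ref{ass}, let $\gamma_*$ be a minimizer for $I(N)$ and let $g=g(\gamma_*)$. Then
\[
\gamma_*=\one_{(0,\lambda_N]}(H_g),\qquad \lambda_N<\lambda_{N+1}<1 .
\]
\end{theorem}

\begin{theorem}[Existence of ground states]\label{th:exist}
Under Assumption \ref{ass}, $I(N)$ is attained and the ED equations have a ground state. The ground states are exactly the fields $g(\gamma_*)$ of the minimizers $\gamma_*$, together with an orthonormal basis of ${\rm Ran}\,\gamma_*$ made of eigenfunctions. Their mass is
\[
\cM=N+I(N)\le(1-c\eps^2)N .
\]
\end{theorem}

We call a solution \emph{spherical} if $U$ is a function of the $h$-distance to some point. Every spherically symmetric static spacetime with a regular centre has this property.

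\begin{theorem}[Symmetry breaking]\label{th:break}
Let $N$ be even, and suppose that $N/2$ is not a sum of distinct squares; for instance $N=4,6,12,14,16,22,24,30$. If $G$ is small enough, no ground state is spherical.
\end{theorem}

\begin{remark}
Definition \ref{def:sol} involves neither $\chi$ nor $\cT$, so the ground states do not depend on these devices. We do not compute $\eps_0$, and we compare masses only within the weak-field class $\cU$. Odd $N$, strong fields and dynamical stability are not treated.
\end{remark}

\section{Properties of the ED energy}\label{sec:prop}

All three theorems rest on the following counterpart of \cite[Theorem 3.1]{Meng}, which is proved in Section \ref{sec:error}.

\begin{theorem}[Error bound for a frozen field]\label{th:error}
Let $\gamma\in\widetilde\Gamma$ and $g\in\cB$, and let $r=\partial_g\cL(\gamma,g)$ be the defect in the field equation. Then
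\[
\Big|E(\gamma)-\cL(\gamma,g)+\frac G2W(r)\Big|\lesssim\eps\,G\,\|r\|_{-1}^2 .
\]
\end{theorem}

\subsection{Expansion of the energy to second order}

\begin{proposition}[Second-order expansion]\label{prop:exp}
Let $\gamma,\gamma+\omega\in\widetilde\Gamma$, $g=g(\gamma)$ and $\Theta=\Theta(\omega,g)$. Then
\begin{equation}\label{eq:exp}
E(\gamma+\omega)=E(\gamma)+\Tr(\omega F(g))-\frac G2W(\Theta)+O\big(\eps G\|\Theta\|_{-1}^2\big).
\end{equation}
In particular $E$ has derivative $F(g(\gamma))$ at $\gamma$, and it is Lipschitz for the trace norm.
\end{proposition}

\begin{proof}
Apply Theorem \ref{th:error} to $(\gamma+\omega,g)$; the defect is $\Theta$. By \eqref{eq:schatten}, $\|\Theta\|_{-1}\lesssim\|\omega\|_{\fS_1}$. Finally, $\|F(g)\|\lesssim1$.
\end{proof}

Since states can be multiplied by constants, the nonincreasing function $I$ is Lipschitz as well.

\begin{lemma}\label{lem:neg}
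For $0<t\le1$, we have $I(tN)\le-ct^3\eps^2N$.
\end{lemma}

\begin{proof}
Fix a normalized $u_0$ whose Fourier transform is smooth and supported in the unit ball. For small $\kappa>0$, project $(\kappa^{3/2}u_0(\kappa\,\cdot),0)$ on the positive subspace of $H_0$ and normalize. The result $\phi$ differs from the initial spinor by $O(\kappa)$ in $L^2$. Moreover $\|\nabla\phi\|_2\le\kappa$ and $\|\hat\phi\|_\infty\lesssim\kappa^{-3/2}$. Set
\[
\gamma=c_0t\kappa^3\int_{|y|\le L/\kappa}\Pi_{\phi(\cdot-y)}\,dy .
\]
The same integral over all $y$ is a Fourier multiplier of norm $O(\kappa^{-3})$. So $\gamma\in\Gamma_{tN}$ for a small absolute $c_0$, and $\cL(\gamma,0)\lesssim tN\kappa^2$.

A fixed fraction of the density $\rho$ of $\gamma$ lies in a ball of radius $O(L/\kappa)$. With $A:=t(\kappa L^5)^{1/2}$, this gives $\|\rho\|_{-1}\gtrsim A$. By \eqref{eq:source2}, $\|\Theta_\phi-(|\phi|^2,0)\|_1\lesssim\kappa$. Then \eqref{eq:PdP}, Young's inequality and $L^{6/5}\subset\dot H^{-1}$ give $\|\Theta(\gamma,0)-(\rho,0)\|_{-1}\lesssim\kappa A$. Theorem \ref{th:error} with $g=0$ now yields
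\[
E(\gamma)\le CtN\kappa^2-ct^2\eps\kappa N .
\]
We take for $\kappa$ a small multiple of $t\eps$.
\end{proof}

\subsection{Minimizers solve the ED equations}
We call $\gamma\in\Gamma_N\setminus\{0\}$ a \emph{bound state} if it is a finite sum $\sum n_j|\psi_j\rangle\langle\psi_j|$, where the $\psi_j$ are orthonormal eigenfunctions of $H_{g(\gamma)}$ with eigenvalues in $(0,1)$. The following is proved in Appendix \ref{app:B}.

\begin{proposition}[Bound states]\label{prop:bound}
Let $\gamma$ be a bound state and $g=g(\gamma)$. Then $g$ and the $\psi_j$ are smooth, and the $\psi_j$ decay exponentially. The gauge condition \eqref{eq:gauge} holds, and so do the Einstein equations with source $\sum n_jT[\psi_j]$. Finally, \eqref{eq:asym} holds with $\cM=\Tr\gamma+E(\gamma)>0$.
\end{proposition}

\begin{lemma}\label{lem:min}
Let $\gamma$ be a minimizer for $I(\nu)$, $0<\nu\le N$, and let $g=g(\gamma)$. Then $H_g$ has infinitely many eigenvalues in $(0,1)$, $\Tr\gamma=\nu$, and
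\begin{equation}\label{eq:EL}
\gamma=\one_{(0,\mu)}(H_g)+\gamma_F,\qquad 0\le\gamma_F\le\one_{\{\mu\}}(H_g),\quad\gamma_F\ne0,
\end{equation}
for some $\mu\in(0,1)$. In particular $\gamma$ is a bound state.
\end{lemma}

\begin{proof}
Write $H=H_g$ and $F=F(g)$. By Proposition \ref{prop:exp}, $\gamma$ minimizes $\Tr(\gamma'F)$ over $\gamma'\in\Gamma_\nu$. Since $F$ commutes with $\cT$, the constraint $\cT\gamma'=\gamma'\cT$ can be dropped. Hence $\gamma=\one_{(-\infty,a)}(F)+\gamma_F$ with $a\le0$ and $0\le\gamma_F\le\one_{\{a\}}(F)$, and $\Tr\gamma=\nu$ if $a<0$. The negative spectrum of $F$ consists of the numbers $\lambda_j-1$. It suffices to show that there are infinitely many of them, since this forces $a<0$.

Write $\gamma=\sum n_j|\phi_j\rangle\langle\phi_j|$, where $n_j>0$ and the $\phi_j$ are eigenvectors of $F$ with nonpositive eigenvalues. Let $\psi_j=\chi(H)\phi_j$. If the eigenvalue is negative, then $\psi_j=\phi_j$ is an eigenfunction of $H$ and \eqref{eq:PdP} applies. If it is zero, then $(H-1)\psi_j=0$, and the product rule gives $\langle\phi_j,dF[k]\phi_j\rangle=\langle\psi_j,dH[k]\psi_j\rangle$. Thus $\Theta(\gamma,g)=\sum n_j\Theta_{\psi_j}$. By \eqref{eq:s}, its first component satisfies $s\ge\frac12\sum n_j|\psi_j|^2$. If $s=0$, then all $\psi_j$ vanish, so $g=0$ and $E(\gamma)=0$, against Lemma \ref{lem:neg}.

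The $U$-component of $\partial_g\cL=0$ reads
\begin{equation}\label{eq:U}
\dv(\mathfrak h\nabla U)=4\pi Gs .
\end{equation}
The Green function of a uniformly elliptic operator in divergence form on $\R^3$ is comparable to $|x-y|^{-1}$ \cite{LSW}. Hence $U\le-c_\gamma/|x|$ for large $|x|$, with $c_\gamma>0$. Let $u=r^{-3/2}u_0(\cdot/r)$, with $u_0$ smooth, normalized and supported in $\{1<|x|<2\}$. For large $r$,
\[
\|H(u,0)\|_2^2=\|e^Uu\|_2^2+\|d_gu\|_2^2\le1-\frac{c_\gamma}{2r}+\frac C{r^2}<1 .
\]
Taking $r=2^n$ gives disjoint supports, so $H^2$ has infinitely many eigenvalues below $1$. The spectrum of $H$ is symmetric, and the claim follows.
\end{proof}

\subsection{Filling of the Fermi shell}
In \cite{BLLS,Meng}, any transfer of charge between two orbitals of the Fermi shell lowers the energy. Here $W$ is indefinite, and two orbitals may have the same density. We therefore test five directions at once.

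\begin{proof}[Proof of Theorem \ref{th:shell}]
By Lemma \ref{lem:min}, we have to show that $\gamma_F=\one_{\{\mu\}}(H_g)$ in \eqref{eq:EL}. Suppose not.

\medskip
\textbf{Step 1. Five directions.}
The operator $\gamma_F$ commutes with $\cT$, so it is diagonal in a basis of $\ker(H_g-\mu)$ made of Kramers pairs. Since $N$ is even, the occupation numbers of these pairs add up to an integer. This integer lies strictly between $0$ and the number of pairs. So there are two orthogonal pairs $\Pi_{\psi_1},\Pi_{\psi_2}$ with occupation numbers $n_1\le n_2$, $n_1<1$, $n_2>0$. Let $(\phi_1,\dots,\phi_4)=(\psi_2,i\psi_2,\cT\psi_2,i\cT\psi_2)$ and
\[
\omega_0=\Pi_{\psi_1}-\Pi_{\psi_2},\qquad \omega_i=\Pi_{(\psi_1+\phi_i)/\sqrt2}-\Pi_{(\psi_1-\phi_i)/\sqrt2}\quad(1\le i\le4).
\]
On the span of the two pairs, $\omega_i^2=1$ for all $i$, and $\omega_i$ anticommutes with $\omega_0$ for $i\ge1$. So for $i\ge1$ and $\kappa>0$, the eigenvalues of $\gamma_*+t(\omega_i+\kappa\omega_0)$ on this span are
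\[
\tfrac12(n_1+n_2)\pm\Big(\big(\tfrac12(n_2-n_1)-t\kappa\big)^2+t^2\Big)^{1/2}.
\]
They lie in $[0,1]$ for small $t>0$, so this operator belongs to $\Gamma_N$. The same holds for $\gamma_*+t\omega_0$. The linear term of \eqref{eq:exp} vanishes in these directions. Let $\Theta_i=(s_i,\tau_i)=\Theta(\omega_i,g)$. Using minimality and letting $\kappa\to0$, we get
\begin{equation}\label{eq:second}
W(\Theta_i)\le C\eps\|\Theta_i\|_{-1}^2,\qquad0\le i\le4 .
\end{equation}

\textbf{Step 2. The negative part of $W$.}
Let $\psi=(u,v)\in\ker(H_g-\mu)$, so that $d_gv=(\mu-e^U)u$ and $d_gu=(\mu+e^U)v$. Put $J_\psi^j={\rm Im}(v^*a^ju)$. Then
\begin{align*}
\dv J_\psi&={\rm Re}\big(v^*d_gu-(d_gv)^*u\big)=(\mu+e^U)|v|^2-(\mu-e^U)|u|^2,\\
q_\psi&=(\mu+e^U)|v|^2+(\mu-e^U)|u|^2 .
\end{align*}
Let $\rho_i$, $q_i$, $J_i$ be obtained from $|\psi|^2$, $q_\psi$, $J_\psi$ by linear extension to $\omega_i$. The two identities above, \eqref{eq:source} and \eqref{eq:s} give
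\[
\mu q_i=(\mu^2-e^{2U})\rho_i+e^U\dv J_i,\qquad s_i=\mu\rho_i+q_i,\qquad\tr\tau_i=-\tfrac12q_i-\tr(\tau_iK).
\]
By \eqref{eq:W}, \eqref{eq:second} and \eqref{eq:GN},
\[
\|\Theta_i\|_{-1}\lesssim\|\tr\tau_i\|_{-1}\lesssim\|q_i\|_{-1}+\eps\|\Theta_i\|_{-1}.
\]
Since $1-\mu\lesssim\eps$, it follows that $\|\rho_i\|_{-1}\lesssim\|q_i\|_{-1}\lesssim\eps\|\rho_i\|_{-1}+\|J_i\|_2$. Hence
\begin{equation}\label{eq:rhoJ}
\|\rho_i\|_{-1}\lesssim\|J_i\|_2 .
\end{equation}

\textbf{Step 3. Contradiction.}
Let $X=\|\psi_1\|_4+\|\psi_2\|_4$. Lemma \ref{lem:eig} gives $\|J_i\|_2+\|\nabla\rho_i\|_2\lesssim\sqrt\eps X^2$. With \eqref{eq:rhoJ},
\[
\|\rho_i\|_2^2\le\|\rho_i\|_{-1}\|\nabla\rho_i\|_2\lesssim\eps X^4 .
\]
Let $r_i$ be the contribution of the upper components to $\rho_i$. By the same lemma, $\|\rho_i-r_i\|_2\lesssim\eps X^2$. We have $r_0=2(|u_1|^2-|u_2|^2)$ and $r_i=4{\rm Re}\,u_1^*w_i$, where $w_i$ is the upper component of $\phi_i$. At each point, $w_1,\dots,w_4$ are orthogonal vectors of length $|u_2|$ in $\C^2\simeq\R^4$. Therefore
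\begin{equation}\label{eq:hopf}
\sum_{i=0}^4r_i^2=4(|u_1|^2-|u_2|^2)^2+16|u_1|^2|u_2|^2=4(|u_1|^2+|u_2|^2)^2 .
\end{equation}
The integral of the right-hand side is at least $cX^4$. We obtain $X^4\lesssim\eps X^4$, which is impossible for small $\eps_0$.
\end{proof}

\section{Existence of ground states}\label{sec:exist}

We use the concentration-compactness method of Lions \cite{Lions}. As in \cite{LL}, binding comes from the Newtonian tail. Below, $\gamma_n\rightharpoonup\gamma$ denotes weak-$*$ convergence in $\fS_1$.

\begin{lemma}\label{lem:weak}
\begin{enumerate}
\item If $\gamma_n\rightharpoonup\gamma$ in $\widetilde\Gamma$, then $g(\gamma_n)\to g(\gamma)$ locally uniformly and $F(g(\gamma_n))\to F(g(\gamma))$ strongly.
\item If $\gamma,\omega_n,\gamma+\omega_n\in\widetilde\Gamma$ and $\omega_n\rightharpoonup0$, then $E(\gamma+\omega_n)-E(\omega_n)\to E(\gamma)$.
\item If $\gamma_n\rightharpoonup\gamma$ in $\Gamma_\nu$, then $\liminf E(\gamma_n)\ge E(\gamma)+I(\nu-\Tr\gamma)$.
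\item For $\gamma\in\Gamma_N$, we have $E(\gamma)\ge-CN\|g(\gamma)\|_\infty^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along a subsequence, $g(\gamma_n)$ converges to some $g\in\cB$, weakly in $\cX$, locally uniformly and in $H^1_{\rm loc}$. By Lemma \ref{lem:op}(4), we can pass to the limit in $\partial_g\cL(\gamma_n,g(\gamma_n))[k]=0$ for $k\in C_c^\infty$. So $g=g(\gamma)$ by uniqueness. The same lemma gives the convergence of $F$.

(2) By Proposition \ref{prop:exp}, part (1) and dominated convergence,
\[
E(\gamma+\omega_n)-E(\omega_n)=\int_0^1\Tr\big(\gamma F(g(t\gamma+\omega_n))\big)dt\longrightarrow\int_0^1\Tr\big(\gamma F(g(t\gamma))\big)dt=E(\gamma).
\]

(3) Let $\Pi$ be a finite-rank projector commuting with $\cT$. Put $\omega_n=\gamma_n-\gamma$ and $\omega_n'=\Pi^\perp\omega_n\Pi^\perp$. By the mean value theorem and (1),
\[
E(\omega_n)-E(\omega_n')=\Tr\big(\omega_n(F_n\Pi+\Pi F_n\Pi^\perp)\big)
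\]
with self-adjoint $F_n\to F(0)$ strongly. The operator multiplying $\omega_n$ converges in norm to a compact operator, so this difference tends to $0$. Next, $\|\omega_n'-\Pi^\perp\gamma_n\Pi^\perp\|_{\fS_1}=\Tr(\Pi^\perp\gamma)$ and $\Pi^\perp\gamma_n\Pi^\perp\in\Gamma_{\nu-\Tr(\Pi\gamma_n)}$. Hence
\[
\liminf E(\omega_n)\ge I(\nu-\Tr(\Pi\gamma))-C\Tr(\Pi^\perp\gamma).
\]
We let $\Pi\uparrow1$ and use (2).

(4) Let $g=g(\gamma)$ and $\eta=\|g\|_\infty+\|\nabla g\|_4$. By \eqref{eq:GN}, $\eta\lesssim\|g\|_\infty^{1/2}$. Testing the field equation with $M^{-1}g$ and using \eqref{eq:opnorm}, we find $|S(g)|\lesssim\|\nabla g\|_2^2\lesssim GN\eta$. By \eqref{eq:opnorm} again, $F(g)\ge F(0)-C\eta\ge-C\eta$.
\end{proof}

\begin{proposition}[Binding]\label{prop:bind}
Let $\nu_1,\nu_2>0$ with $\nu_1+\nu_2\le N$. Then $I(\nu_1+\nu_2)\le I(\nu_1)+I(\nu_2)$. The inequality is strict if $I(\nu_1)$ and $I(\nu_2)$ are attained.
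\end{proposition}

\begin{proof}
Take $\gamma_i\in\Gamma_{\nu_i}$ and translate $\gamma_2$ by a vector $y$ of fixed direction and length $D\to\infty$. We keep the name $\gamma_2$ for the translate. Then $\eta:=\|\gamma_1^{1/2}\gamma_2^{1/2}\|\to0$ and $\gamma_1+\gamma_2\le1+\eta$. Dividing by $1+\eta$, we get
\[
I(\nu_1+\nu_2)\le E(\gamma_1+\gamma_2)+CN\eta .
\]
Lemma \ref{lem:weak}(2) gives the first claim.

Now let the $\gamma_i$ be minimizers, with fields $g_i$ and masses $\cM_i>0$. In the rest of this proof, constants may depend on everything except $D$. By Lemma \ref{lem:min} and Proposition \ref{prop:bound}, $\eta$ is exponentially small in $D$. It suffices to prove that
\begin{equation}\label{eq:newton}
E(\gamma_1+\gamma_2)=E(\gamma_1)+E(\gamma_2)-\frac{G\cM_1\cM_2}D+o(D^{-1}).
\end{equation}
We apply Theorem \ref{th:error} with $g=g_1+g_2\in\cB$. Let $y_1=0$ and $y_2=y$. By \eqref{eq:asym}, $|g_i|\lesssim\langle x-y_i\rangle^{-1}$ and $|\nabla g_i|\lesssim\langle x-y_i\rangle^{-2}$. So for $i\ne j$,
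\begin{equation}\label{eq:cross}
\|\langle x-y_i\rangle^{-2}g_j\|_{H^1}+\big\||g_j||\nabla g_i|\big\|_2+\big\||\nabla g_i||\nabla g_j|+|g_j||\nabla g_i|^2\big\|_{6/5}\lesssim D^{-1}.
\end{equation}
Subtracting the field equations of $g_1$ and $g_2$, we write the defect as
\[
r[k]=\sum_i\Tr\big(\gamma_i(dF(g)-dF(g_i))[k]\big)+G^{-1}\big(dS(g)-dS(g_1)-dS(g_2)\big)[k].
\]
By \eqref{eq:weight}, \eqref{eq:cross} and Hardy's inequality, $\|r\|_{-1}\lesssim D^{-1}$. Hence $E(\gamma_1+\gamma_2)=\cL(\gamma_1+\gamma_2,g)+O(D^{-2})$.

The same field equations give
\begin{multline*}
\cL(\gamma_1+\gamma_2,g)-E(\gamma_1)-E(\gamma_2)=\sum_{i\ne j}\Tr\big(\gamma_i(F(g)-F(g_i)-dF(g_i)[g_j])\big)\\
+G^{-1}\big(S(g)-S(g_1)-S(g_2)-dS(g_1)[g_2]-dS(g_2)[g_1]\big).
\end{multline*}
The traces are $O(D^{-2})$ by \eqref{eq:weight} and \eqref{eq:cross}. The last bracket equals
\[
\frac12\sum_{i\ne j}\int\big(Q_g-Q_{g_i}-dQ_{g_i}[g_j]\big)(\nabla g_i,\nabla g_i)+\int(Q_g-Q_{g_1}-Q_{g_2})(\nabla g_1,\nabla g_2).
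\]
The first form is $O(|g_j|^2)$, and the second is $-Q_0+O(|g_1||g_2|)$. By \eqref{eq:cross}, the bracket is $-\int Q_0(\nabla g_1,\nabla g_2)+O(D^{-2})$. We rescale $x$ by $D$ and use \eqref{eq:asym} and dominated convergence. With $e=y/D$,
\[
D\int Q_0(\nabla g_1,\nabla g_2)\longrightarrow\frac{G^2\cM_1\cM_2}{4\pi}\int\nabla\frac1{|z|}\cdot\nabla\frac1{|z-e|}\,dz=G^2\cM_1\cM_2 .
\]
This proves \eqref{eq:newton}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Let $0<\nu\le N$ and let $\gamma_n$ be a minimizing sequence for $I(\nu)<0$. By Lemma \ref{lem:weak}(4), we can translate so that $|g(\gamma_n)(0)|$ stays away from $0$. Along a subsequence $\gamma_n\rightharpoonup\gamma$, and $\gamma\ne0$ by Lemma \ref{lem:weak}(1). With $\nu_1=\Tr\gamma$, Lemma \ref{lem:weak}(3) and Proposition \ref{prop:bind} give
\[
I(\nu)\ge E(\gamma)+I(\nu-\nu_1)\ge I(\nu_1)+I(\nu-\nu_1)\ge I(\nu).
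\]
So $I(\nu_1)$ is attained and $I(\nu)=I(\nu_1)+I(\nu-\nu_1)$. Suppose that $\nu_1<\nu$. The same argument for $\nu-\nu_1$ gives $\nu_2>0$ such that $I(\nu_2)$ is attained and
\[
I(\nu)=I(\nu_1)+I(\nu_2)+I(\nu-\nu_1-\nu_2)>I(\nu_1+\nu_2)+I(\nu-\nu_1-\nu_2)\ge I(\nu).
\]
This is absurd, so $I(\nu)$ is attained.

By Theorem \ref{th:shell} and Proposition \ref{prop:bound}, each minimizer for $I(N)$ gives an $N$-fermion solution of mass $N+I(N)$. Lemma \ref{lem:neg} bounds this mass.

Conversely, let $(g,\psi_1,\dots,\psi_N)$ be any $N$-fermion solution. Put $\gamma=\sum|\psi_j\rangle\langle\psi_j|$ and $\bar\gamma=\frac12(\gamma+\cT\gamma\cT^{-1})\in\Gamma_N$. By \eqref{eq:T}, \eqref{eq:gauge} and \eqref{eq:PdP}, $g$ is a critical point of $\cL(\gamma,\cdot)=\cL(\bar\gamma,\cdot)$. So $g=g(\bar\gamma)$, and $\bar\gamma$ is a bound state. By Proposition \ref{prop:bound}, \eqref{eq:asym} holds with
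\[
\cM=N+E(\bar\gamma)\ge N+I(N).
\]
In case of equality, $\bar\gamma$ is a minimizer, hence a projector. Projectors are extreme points of $\{0\le\gamma'\le1\}$, so $\gamma=\bar\gamma$.
\end{proof}

\section{Ground states need not be spherical}\label{sec:break}

We use the level ordering theorem of Baumgartner, Grosse and Martin \cite{BGM}. Let $V$ be a smooth radial potential on $\R^3$, and let $e(k,\ell)$ be the eigenvalue of $-\Delta+2V$ with $k$ radial nodes and angular momentum $\ell$. If $\Delta V>0$, then
\begin{equation}\label{eq:BGM}
e(k,\ell+1)<e(k+1,\ell).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:break}]
Fix an even $N$, and suppose that there are spherical ground states, centred at the origin, along a sequence $G\to0$. We show that $n=N/2$ is a sum of distinct squares. Constants may now depend on $N$, and we pass to subsequences freely. Let $\psi_1,\psi_2,\dots$ be orthonormal eigenfunctions for $\lambda_1\le\lambda_2\le\cdots$.

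\medskip
\textbf{Step 1. The Newtonian limit.}
Let $\delta=\|g\|_\infty+\|\nabla g\|_3+\|\nabla g\|_4$, and let $\psi$ be a unit vector in the span of $\psi_j,\cT\psi_j$, $j\le N+1$. Lemma \ref{lem:eig} gives $\|\nabla\psi\|_2\lesssim\delta^{1/2}$, hence $\||\psi|^2\|_{6/5}\lesssim\delta^{1/4}$ and $\||\psi|^2\|_2\lesssim\delta^{3/4}$. Together with \eqref{eq:source2}, it also gives
\begin{equation}\label{eq:NR}
\|\Theta_\psi-(|\psi|^2,0)\|_{6/5}\lesssim\delta^{3/4},\qquad\|\Theta_\psi-(|\psi|^2,0)\|_2\lesssim\delta^{5/4}.
\end{equation}
The field equation \eqref{eq:field} and \eqref{eq:N} then yield $\|\nabla g\|_2\lesssim G\delta^{1/4}$ and $\|\nabla^2g\|_2\lesssim G\delta^{3/4}$. By \eqref{eq:GN}, $\delta\lesssim G\delta^{1/2}$, that is, $\delta\lesssim G^2$.

Set $\tilde g=G^{-2}g(\cdot/G)$ and $\tilde\psi_j=G^{-3/2}\psi_j(\cdot/G)$. These are bounded in $\cX$ and $H^1$ respectively. In $\dot H^{-1}$,
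\begin{equation}\label{eq:poisson}
\Delta\tilde U=4\pi\sum_{j\le N}|\tilde\psi_j|^2+o(1),\qquad\Delta\tilde K=o(1).
\end{equation}
The functions $\tilde U$ are bounded in $L^6\cap C^{1/2}$. They are constant on the spheres of a metric that tends uniformly to $I$. So they decay uniformly at infinity, and they converge uniformly to a radial function $V$ with $\Delta V\ge0$.

\medskip
\textbf{Step 2. Convergence of the levels.}
Since $\D_g$ anticommutes with $\beta$,
\[
\|H_g\psi\|_2^2=\|\D_g\psi\|_2^2+\|e^U\psi\|_2^2+O(\delta\|\psi\|_2\|\nabla\psi\|_2),\qquad\|\D_g\psi\|_2=(1+O(\delta))\|\nabla\psi\|_2
\]
for all $\psi\in H^1$. After rescaling, $G^{-2}(H_g^2-1)$ therefore converges to $-\Delta+2V$ in norm from $H^1$ to $H^{-1}$. Let $e_1\le e_2\le\cdots$ be the min-max values of the scalar operator $-\Delta+2V$. Counting multiplicities, we get $G^{-2}(\lambda_{2j}^2-1)\to e_j$.

By \eqref{eq:poisson}, $G^{-3}S(g)\ge-o(1)$, while $G^{-2}I(N)\le-c$. Hence $e_1<0$ and $V\ne0$. So $V\le-c/|x|$ at infinity, and all $e_j$ are negative. As $V$ is compact from $H^1$ to $H^{-1}$, the $\tilde\psi_j$ with $j\le N+1$ converge in $H^1$ to orthonormal eigenfunctions $\phi_j$ of $-\Delta+2V$. Their lower components vanish. Thus $V$ is smooth and $\Delta V\ge4\pi|\phi_1|^2>0$.

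\medskip
\textbf{Step 3. The gap persists.}
Suppose that $e_n=e_{n+1}$, so that $\lambda_{N+1}-\lambda_N=o(G^2)$. Let $\psi$ be a unit combination of $\psi_N,\cT\psi_N,\psi_{N+1},\cT\psi_{N+1}$ with fixed coefficients, and let $\phi$ be its rescaled limit. By Theorem \ref{th:shell}, $\gamma_*+\Pi_\psi-\Pi_{\psi_N}\in\Gamma_N$. Then \eqref{eq:exp} and \eqref{eq:NR} give
\[
0\le G^{-2}\big(E(\gamma_*+\Pi_\psi-\Pi_{\psi_N})-E(\gamma_*)\big)\longrightarrow-8\pi\big\||\phi|^2-|\phi_N|^2\big\|_{-1}^2 .
\]
So all unit vectors in the span of the two limiting Kramers pairs have the same density. The five functions $r_i$ built from these pairs then vanish, which contradicts \eqref{eq:hopf}. Hence $e_n<e_{n+1}$.

\medskip
\textbf{Step 4. Counting.}
Let $L_k$ be the number of $\ell\ge0$ with $e(k,\ell)\le e_n$. The levels increase with $\ell$ and have multiplicity $2\ell+1$. So Step 3 gives $n=\sum_kL_k^2$. By \eqref{eq:BGM}, $L_k>L_{k+1}$ whenever $L_{k+1}\ge1$. Thus $n$ is a sum of distinct squares.
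\end{proof}

\section{The self-consistent field and the error bound}\label{sec:error}

The equation $\partial_g\cL(\gamma,g)=0$ reads
\begin{equation}\label{eq:field}
-M\Delta g+\cN(g)=-G\,\Theta(\gamma,g),\qquad \cN(g):=-\dv\big((Q_g-Q_0)\nabla g\big)+\tfrac12dQ_g(\nabla g,\nabla g).
\end{equation}
For $g\in\cU$, the H\"older and Sobolev inequalities give
\begin{gather}
\|\cN(g)\|_{-1}\lesssim[g]\,\|\nabla g\|_2,\qquad\|\cN(g)\|_2\lesssim[g]\,\|\nabla^2g\|_2,\label{eq:N}\\
d^2S(g)[k,l]=\int\nabla k\cdot M\nabla l+O\big([g]\,\|\nabla k\|_2\|\nabla l\|_2\big).\label{eq:d2S}
\end{gather}
For $\gamma\in\widetilde\Gamma$ we have $\|\gamma\|_{\fS_r}\le2N^{1/r}$. This is where the exclusion principle enters. By \eqref{eq:schatten},
\begin{equation}\label{eq:matter}
\|\Theta(\gamma,g)\|_{-1}\lesssim N^{5/6},\quad\|\Theta(\gamma,g)\|_2\lesssim N^{1/2},\quad|\Tr(\gamma\,d^2F(g)[k,l])|\lesssim N^{2/3}\|\nabla k\|_2\|\nabla l\|_2 .
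\end{equation}
The last term contains the response of the Dirac sea to a change of the field.

\begin{proof}[Proof of Lemma \ref{lem:field}]
The critical points are the fixed points of
\[
\Phi(g):=-(-\Delta)^{-1}M^{-1}\big(G\,\Theta(\gamma,g)+\cN(g)\big).
\]
By \eqref{eq:N} and \eqref{eq:matter}, there is an absolute $C_1$ such that, on $\cU$,
\[
\|\nabla\Phi(g)\|_2\le C_1\eps L^{1/2}+C_1\delta_0\|\nabla g\|_2,\qquad\|\nabla^2\Phi(g)\|_2\le C_1\eps L^{-1/2}+C_1\delta_0\|\nabla^2g\|_2 .
\]
We take $C_1\delta_0\le\frac12$ and $R=4C_1$. By \eqref{eq:GN}, $[g]\lesssim\eps$ on $\cB$, so $\cB\subset\cU$. The two bounds show that $\Phi(\cB)\subset\cB$ and that every fixed point in $\cU$ lies in $\frac12\cB$. By \eqref{eq:d2S} and \eqref{eq:matter}, on $\cB$ we have
\begin{equation}\label{eq:hess}
G\,\partial_g^2\cL(\gamma,g)[k,l]=\int\nabla k\cdot M\nabla l+O\big(\eps\|\nabla k\|_2\|\nabla l\|_2\big).
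\end{equation}
Hence $\Phi$ is a contraction of the convex set $\cB$ for the norm $\|\nabla\cdot\|_2$, and $\cB$ is complete for this norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:error}]
Let $k=g-g(\gamma)$. We integrate \eqref{eq:hess} once and twice along the segment from the critical point $g(\gamma)$ to $g$. This gives
\[
\|Gr+M\Delta k\|_{-1}\lesssim\eps\|\nabla k\|_2,\qquad G\big(\cL(\gamma,g)-E(\gamma)\big)=\frac12\int\nabla k\cdot M\nabla k+O(\eps\|\nabla k\|_2^2).
\]
The first relation implies $\|\nabla k\|_2\lesssim G\|r\|_{-1}$ and $\int\nabla k\cdot M\nabla k=G^2W(r)+O(\eps G^2\|r\|_{-1}^2)$. We insert this into the second.
\end{proof}

\appendix

\section{Operator estimates}\label{app:A}

\begin{lemma}\label{lem:op}
Let $\delta_0$ be small, $g\in\cU$ and $k,l\in\cX$.
\begin{enumerate}
\item $H_g$ is self-adjoint on $H^1$. It is an isomorphism from $H^s$ to $H^{s-1}$ for $s=-1,0,1,2$, uniformly in $g$. Its spectrum is symmetric, its essential spectrum is $\R\setminus(-1,1)$, and $|H_g|\ge1-C(\|g\|_\infty+\|\nabla g\|_3)$.
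\item The maps $g\mapsto\chi(H_g)$ and $g\mapsto F(g)$ are smooth, with values in the bounded operators from $L^2$ to $H^1$. Moreover
\begin{gather}
\|dF(g)[k]\|\lesssim\|k\|_\infty+\|\nabla k\|_4,\label{eq:opnorm}\\
\|dF(g)[k]\|_{\fS_6}\lesssim\|\nabla k\|_2,\quad\|dF(g)[k]\|_{\fS_2}\lesssim\|k\|_2,\quad\|d^2F(g)[k,l]\|_{\fS_3}\lesssim\|\nabla k\|_2\|\nabla l\|_2 .\label{eq:schatten}
\end{gather}
\item If $\langle x\rangle^2\psi\in L^2$, then
\begin{equation}\label{eq:weight}
|\langle\psi,d^2F(g)[k,l]\psi\rangle|\lesssim\|\langle x\rangle^2\psi\|_2^2\,\|\langle x\rangle^{-2}k\|_{H^1}\|\langle x\rangle^{-2}l\|_{H^1}.
\end{equation}
\item Let $g_n\in\cU$ converge weakly to $g$ in $\cX$. Then $F(g_n)\to F(g)$ strongly. For $k\in C_c^\infty$, the compact operators $dF(g_n)[k]$ converge in norm to $dF(g)[k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $H_g=A(g)\cdot p+B(g)\nabla g+e^U\beta$ with smooth matrix functions $A$ and $B$. Sobolev's inequality bounds $H_g-H_0:H^1\to L^2$ by $C(\|g\|_\infty+\|\nabla g\|_3)$, and $H_g-H_0:H^2\to H^1$ by $C[g]$. Duality gives the cases $s=0,-1$. The difference $H_g-H_0$ is compact from $H^1$ to $H^{-1}$, so $H_g^{-1}-H_0^{-1}$ is compact. Finally, $H_g$ anticommutes with $(u,v)\mapsto(v,-u)$.

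(2) Let $R_z=(H_g-z)^{-1}$. By (1) and $R_z=R_0+zR_0R_z$, the norm of $R_z:H^{s-1}\to H^s$ is $O(|{\rm Im}\,z|^{-1})$ for bounded $z$ and $s=-1,0,1,2$. The Helffer--Sj\"ostrand formula \cite{Davies} for the function $x(x-1)\chi(x)^2$ gives
\[
F(g)=\int R_0R_z\,dm(z).
\]
Here $m$ is a fixed complex measure of compact support, and $\int|{\rm Im}\,z|^{-n}d|m|<\infty$ for every $n$. The same holds for $\chi(H_g)$, and smoothness follows.

Write $R^a$ for any product of $a$ resolvents. Then $dF[k]$ is an integral of terms $R^a\,dH[k]\,R^b$ with $a+b=3$. Likewise $d^2F[k,l]$ is an integral of terms
\begin{equation}\label{eq:terms}
R^a\,dH[k]\,R^b\,dH[l]\,R^c\quad(a+b+c=4),\qquad R^a\,d^2H[k,l]\,R^b\quad(a+b=3),
\end{equation}
and of those with $k$ and $l$ exchanged. All exponents are at least $1$. The norm of $dH[k]:H^1\to L^2$ is $O(\|k\|_\infty+\|\nabla k\|_4)$, which gives \eqref{eq:opnorm}.

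We use the Kato--Seiler--Simon inequality $\|f_1(x)f_2(p)\|_{\fS_r}\lesssim\|f_1\|_r\|f_2\|_r$, valid for $r\ge2$ \cite[Theorem 4.1]{Simon}. It implies
\begin{equation}\label{eq:KSS}
\|w\langle p\rangle^{-1}\|_{\fS_6}\lesssim\|w\|_6,\qquad\|w\langle p\rangle^{-2}\|_{\fS_2}+\|\langle p\rangle^{-1}w\langle p\rangle^{-1}\|_{\fS_2}\lesssim\|w\|_2 .
\end{equation}
Now $dH[k]=w_1\cdot p+w_2+w_3$ with $|w_1|+|w_2|\lesssim|k|$ and $|w_3|\lesssim|\nabla k|+|k||\nabla g|$. So $dH[k]$ has $\fS_6$ norm $O(\|\nabla k\|_2)$ as a map $H^2\to L^2$, as a map $H^1\to H^{-1}$, and by symmetry as a map $L^2\to H^{-2}$. This gives the first bound in \eqref{eq:schatten}. It also bounds the first term of \eqref{eq:terms} in $\fS_3$. Indeed, from right to left the spaces are
\begin{align*}
(a,b,c)=(1,1,2):&\quad L^2\to H^2\to L^2\to H^1\to H^{-1}\to L^2,\\
(a,b,c)=(1,2,1):&\quad L^2\to H^1\to H^{-1}\to H^1\to H^{-1}\to L^2,
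\end{align*}
and the case $(2,1,1)$ follows by taking adjoints. Next, $d^2H[k,l]$ is a sum of products of a function $O(|k|)$ with an operator of the form just described for $l$, and of the same with $k$ and $l$ exchanged. So it lies in $\fS_3$ as a map $H^2\to H^{-1}$, and by symmetry as a map $H^1\to H^{-2}$. This proves the third bound.

For the second bound, write $B\nabla k=[\nabla,Bk]-(\nabla B)k$. Every term of $dH[k]$ then has the form $wp$, $pw$, $w$ or $(\nabla g)w$ with $|w|\lesssim|k|$. Since $\langle p\rangle^{-1}|\nabla g|$ is bounded, \eqref{eq:KSS} shows that $dH[k]:H^2\to H^{-1}$ has $\fS_2$ norm $O(\|k\|_2)$. The same holds from $H^1$ to $H^{-2}$.

(3) We have $[x_j,R_z]=-iR_zA^j(g)R_z$. Using this twice, we see that $R_z$ maps $\langle x\rangle^{-2}H^{s-1}$ to $\langle x\rangle^{-2}H^s$ for $s=1,2$, with norm $O(|{\rm Im}\,z|^{-3})$, and $O(1)$ for $z=0$. So the outer resolvents in \eqref{eq:terms} pass one weight $\langle x\rangle^{-2}$ to $k$ and one to $l$. We conclude as in (2).

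(4) We have $g_n\to g$ locally uniformly and in $W^{1,4}_{\rm loc}$. So $H_{g_n}\to H_g$ strongly as maps $H^1\to L^2$ and $L^2\to H^{-1}$, and the resolvents converge strongly in the opposite directions. Also $dH_{g_n}[k]\to dH_g[k]$ in norm as compact maps $H^1\to H^{-1}$. Both claims follow by dominated convergence in $z$.
\end{proof}

\section{Regularity and decay of bound states}\label{app:B}

\begin{lemma}\label{lem:eig}
Let $g\in\cU$ and $\delta=\|g\|_\infty+\|\nabla g\|_3+\|\nabla g\|_4$. Let $\psi=(u,v)$ be an eigenfunction of $H_g$ with eigenvalue $\lambda\in(0,1)$. Then $e^{\kappa\langle x\rangle}\psi\in H^2$ for some $\kappa>0$, and
\[
\|\nabla\psi\|_r+\|v\|_r+\big\||\nabla g|\psi\big\|_r\lesssim\sqrt\delta\,\|\psi\|_r,\qquad r=2,4 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:op}(1), $\psi\in H^2$ and $1-\lambda\lesssim\delta$. Let $w=(w_1,w_2)=(H_0-1)\psi$. Since $H^1\subset L^6$ and $W^{1,4}\subset L^\infty$, both $w$ and $|\nabla g|\psi$ have $L^r$ norm $O(\delta\|\psi\|_{W^{1,r}})$. By Mikhlin's theorem, $\|\psi\|_{W^{1,r}}\lesssim\|H_0\psi\|_r\le\|\psi\|_r+\|w\|_r$. Hence $\|\psi\|_{W^{1,r}}\lesssim\|\psi\|_r$ and $\|w\|_r\lesssim\delta\|\psi\|_r$. In components,
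\[
\sigma\cdot p\,v=w_1,\qquad\sigma\cdot p\,u=2v+w_2,\qquad\text{so}\qquad u=(\delta-\Delta)^{-1}(\delta u+2w_1+\sigma\cdot p\,w_2).
\]
Mikhlin's theorem gives $\|\nabla u\|_r\lesssim\sqrt\delta\|\psi\|_r$. The first two equations then bound $\nabla v$ and $v$.

If $\phi\in H^1$ is supported far from the origin, then $\|(H_g-\lambda)\phi\|_2\ge\frac12(1-\lambda)\|\phi\|_{H^1}$. We apply this to $\phi=\zeta e^{\kappa\min(\langle x\rangle,n)}\psi$, where $\zeta$ cuts off a large ball and $\kappa$ is small. Letting $n\to\infty$ gives $e^{\kappa\langle x\rangle}\psi\in H^1$. Then $H_g(e^{\kappa\langle x\rangle}\psi)\in H^1$, and the $H^2$ bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $\Theta=(s,\tau)=\sum n_j\Theta_{\psi_j}$ and $q=\sum n_jq_{\psi_j}$. By \eqref{eq:source2} and Lemma \ref{lem:eig}, $e^{\kappa|x|}\Theta\in L^1\cap L^6$ for some $\kappa>0$.

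\medskip
\textbf{Step 1. Regularity.}
By \eqref{eq:field}, $w=\Delta g\in L^2$ solves
\[
w=c(g)\nabla^2\Delta^{-1}w+w_0,\qquad|c(g)|\lesssim\eps,\quad|w_0|\lesssim|\nabla g|^2+G|\Theta| .
\]
By the Calder\'on--Zygmund inequality, the Neumann series converges in $L^2\cap L^r$ for $r=\frac65,3,6$, provided that $w_0\in L^r$. This holds for $r=\frac65$ and $r=3$. Then $\nabla g\in W^{1,3}\subset L^{12}$, so it holds for $r=6$ too. Thus $g\in C^{1,1/2}$. Interior Schauder estimates, applied in turn to the Dirac equations and to \eqref{eq:field}, give smoothness. Since $g\in L^6$ and $\nabla^2g\in L^{6/5}$, we also get $\Delta g\in L^1$.

\medskip
\textbf{Step 2. The gauge condition.}
We use the Bianchi identity in the usual way; see for instance \cite{ABS}. Let $X\in C_c^\infty(\R^3;\R^3)$, and test the field equation with the Lie derivative of $(U,h)$ along $X$. The Einstein--Hilbert part contributes nothing, by invariance. The matter part contributes nothing either, by \eqref{eq:T} and $\dv T=0$. Hence $\int Y\cdot\delta Y=0$, where
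\[
\delta Y=\Delta X+\dv Z,\qquad|Z|\lesssim|K||\nabla X|+|\nabla K||X| .
\]
Therefore $|\int\nabla Y\cdot\nabla X|\lesssim\eps\|\nabla Y\|_2\|\nabla X\|_2$. As $Y\in H^1$, this forces $Y=0$. The gauge term then drops out of \eqref{eq:field}, which becomes the $00$ and $ij$ components of the Einstein equations. The $0j$ components vanish on both sides, because $\mathbf g$ is static and $\gamma$ commutes with $\cT$.

\medskip
\textbf{Step 3. Decay.}
For large $\ell$, the field $g_\ell=g(\ell\,\cdot)$ solves \eqref{eq:field} with right-hand side $f_\ell=-G\ell^2\Theta(\ell\,\cdot)$. This right-hand side is exponentially small in $L^6_{\rm loc}(\R^3\setminus\{0\})$. Let $\zeta$ be a cutoff supported in a ball $B$ away from the origin. An integration by parts gives
\[
\|\zeta\nabla g_\ell\|_{2r}^2\le\|g\|_\infty\big(C\|\zeta^2\nabla^2g_\ell\|_r+C_\zeta\|\nabla g_\ell\|_{L^r(B)}\big).
\]
So the term $\cN(g_\ell)$ can be absorbed in the Calder\'on--Zygmund inequality, and
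\[
\|\zeta^2\nabla^2g_\ell\|_r\le C_\zeta\big(\|g_\ell\|_{W^{1,r}(B)}+\|f_\ell\|_{L^r(B)}\big),\qquad r=\tfrac65,2,6 .
\]
The Laplacian of $\ell g_\ell$ is bounded in $L^1$ and tends to $\int\Delta g$ times the Dirac mass at the origin. Hence $\ell g_\ell$ is bounded in $W^{1,6/5}_{\rm loc}$, and it tends to $(c_U,c_K)/|x|$ in distributions, for some constants $c_U,c_K$. Applying the last estimate three times, we find that $\ell g_\ell$ is bounded in $W^{2,6}_{\rm loc}(\R^3\setminus\{0\})$. So it converges in $C^1_{\rm loc}(\R^3\setminus\{0\})$.

In the limit, \eqref{eq:gauge} becomes $(c_K-\frac12(\tr c_K)I)x=0$ for all $x$, so $c_K=0$. Integrating \eqref{eq:U} over large balls gives $c_U=-G\int s$. This is \eqref{eq:asym} with $\cM=\int s$, and $\cM>0$ by \eqref{eq:s}.

\medskip
\textbf{Step 4. The mass.}
Conformal variations of $h$ and \eqref{eq:source} give
\[
(2|\nabla U|_h^2-R_h)\sqrt{\det h}=16\pi Gq .
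\]
Since $Y=0$, the left-hand side differs from the integrand in \eqref{eq:S} by the divergence of a vector field of size $O(|\nabla K|)=o(|x|^{-2})$. Hence $S(g)=G\int q$. Let $\lambda_j$ be the eigenvalue of $\psi_j$. By \eqref{eq:s},
\[
\Tr\gamma+E(\gamma)=\sum_jn_j\lambda_j+\int q=\int s=\cM .\qedhere
\]
\end{proof}

\end{document}
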